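\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Av}{\operatorname{Av}}

\begin{document}

\begin{center}
{\bf\large Infinite Cycles of the Interchange Process\\[.3cm]
and T\'oth's Conjecture on Hierarchical Groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vglue.5cm
\centerline{\bf Abstract}
\vglue.4cm
T\'oth's conjecture links infinite cycles of the interchange process to transience of the underlying random walk. We prove both directions of its hierarchical version. The result holds for every hierarchical group, for all summable rates that are non-increasing in the distance, and for every cycle weight $\theta>0$, including the weight $\theta=2$ of the quantum Heisenberg ferromagnet. For $\theta=1$ we also show that the density of infinite cycles is continuous at all times. Under a regularity condition on the rates, it equals the mass of the macroscopic cycles, whose lengths are Poisson--Dirichlet distributed. For geometric rates we obtain the exact large time asymptotics of the density of finite cycles. It is a spin wave law with a non-constant log-periodic amplitude.

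\section{Introduction}

The purpose of this paper is to determine exactly when the interchange process on a hierarchical group has infinite cycles, and to describe the phase in which they occur. We first explain the question and what is known about it.

In the {\it interchange process}, or random stirring \cite{Har}, there is one particle at each site of a countable set. Each pair of sites has a Poisson clock, and when it rings the two particles there are exchanged. A single particle performs a random walk, and at time $\beta$ all the particles together define a permutation $\pi_\beta$. T\'oth \cite{T} showed that weighting this permutation by $\theta^{\#\rm cycles}$, with $\theta=2$, gives a representation of the spin $1/2$ quantum Heisenberg ferromagnet at inverse temperature $\beta$, in which long cycles produce magnetization. {\it T\'oth's conjecture} says that on $\mathbb Z^d$ infinite cycles appear for large $\beta$ if $d\geq3$, and never appear if $d\leq 2$. In its general form, for spatially homogeneous models, it predicts that
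\begin{equation}\label{eq:1.1}
\hbox{infinite cycles occur for large $\beta$ if the walk is transient, and never otherwise.}
\end{equation}
Goldschmidt, Ueltschi and Windridge \cite{GUW} conjectured further that in a large box the long cycles are macroscopic and have Poisson--Dirichlet lengths. A basic difficulty is the lack of monotonicity: an additional transposition may join two cycles, but it may also cut one.

Infinite cycles on regular trees were obtained by Angel \cite{An} and Hammond \cite{Ham}. On the complete graph, Schramm \cite{S} proved the Poisson--Dirichlet law, and Bj\"ornberg \cite{B} found large cycles in the weighted model. Alon and Kozma \cite{AK} developed an approach through characters of the symmetric group, and Adamczak, Kotowski and Mi\l o\'s \cite{AKM} treated the Hamming graph. Elboim and Sly \cite{ES} proved that there are infinite cycles on $\mathbb Z^d$ for $d\geq5$, $\theta=1$ and large $\beta$. These results concern models of mean field type, or walks that are far from recurrent. They do not locate the boundary predicted by \eqref{eq:1.1}.

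Hierarchical models were introduced into statistical mechanics by Dyson \cite{D1}. They suit this question because their random walks cover every dimension. The $c$-random walk on the hierarchical group of order $M$, where $0<c<M$, has return probabilities of order $t^{-d/2}$ with $d=2\log M/\log(M/c)$; see \cite{DGW}. Thus $c=1$, $c=M^{1/3}$ and $c=M^{1/2}$ correspond to $d=2,3,4$. More general rates give walks that are arbitrarily close to the border between recurrence and transience.

We prove \eqref{eq:1.1} for all hierarchical models with non-increasing rates, and for all $\theta>0$ (Theorem 2.1). For $\theta=1$ we prove that the transition is continuous (Theorem 2.3), we obtain the Poisson--Dirichlet law at every $\beta$ (Theorem 2.5), and we find the density of finite cycles as $\beta\to\infty$ (Theorem 2.7). The proofs use the ultrametric structure in an essential way, and they do not settle the conjecture on $\mathbb Z^d$.

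The argument starts from the fact that the stirring generators of different balls commute. This lets us perform the transpositions in order of increasing range without changing the law of $\pi_\beta$. The cycle lengths then follow a split-and-merge dynamics in a growing volume. We follow their empirical Laplace transform, with a parameter proportional to the time that remains. Mergers compensate for the decrease of the parameter. Splittings give a source term, and its integral is finite precisely when the walk is transient. This proves the recurrent half. The transient half needs in addition a martingale construction, which controls the rare balls where long cycles are scarce.

Some ingredients are borrowed. Centrality of the sum of all transpositions goes back, in this context, to \cite{DS}. Commuting block operators are used for Heisenberg models in \cite{BRR}. Following a Laplace transform along characteristics is the classical way to solve the coagulation equation with multiplicative kernel (see \cite{Al}). The fact that cycle weights change the rates only by bounded factors is used, in other forms, in \cite{B,AKM}.

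Section 2 describes the model and states the theorems. Section 3 contains the proofs, and Section 4 lists some questions that remain.

We write $x\sim y$ if $x/y\to1$. The predictable quadratic variation of a martingale $U$ is $\langle U\rangle$. The letter $C$ denotes positive constants that may change from line to line.

\section{Results}

\subsection{Description of the model}

Fix integers $M_1,M_2,\ldots\geq2$. The hierarchical group is $\Omega=\bigoplus_{j\geq1}\mathbb Z/M_j\mathbb Z$, with $|0|=0$ and $|x|=\max\{j:x_j\neq0\}$ for $x\neq 0$. The ball $B_n=\{x:|x|\leq n\}$ is a subgroup with $V_n=M_1\cdots M_n$ elements ($V_0=1$). Its cosets will be called $n$-balls. Let
\begin{equation}\label{eq:2.1}
J_1\geq J_2\geq\ldots>0,\qquad \sum_jV_jJ_j<\infty .
\end{equation}
Each pair $\{x,y\}$ has an independent clock of rate $J_{|x-y|}$. When it rings, the current permutation $\pi$ is replaced by $(x\,y)\pi$. We start from the identity. The total rate at a site is finite, so the permutation $\pi_\beta$ at time $\beta$ is well defined. Let $L$ be the length of the cycle containing $0$, and put
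$$\rho(\beta)=P(L=\infty).$$
By translation invariance and ergodicity, $\pi_\beta$ has an infinite cycle almost surely if $\rho(\beta)>0$, and almost surely has none if $\rho(\beta)=0$.

Let $p_t$ be the probability that the particle starting at $0$ is at $0$ at time $t$, and let $G=\int_0^\infty p_t\,dt$. The walk is transient if and only if $G<\infty$. Denote
\begin{equation}\label{eq:2.2}
r_j=V_j(J_j-J_{j+1}),\qquad R_j=\sum_{i>j}r_i .
\end{equation}
Formula \eqref{eq:3.1} below gives $G=\sum_{j\geq0}(V_j^{-1}-V_{j+1}^{-1})/R_j$. Hence transience means that $\sum_j1/(V_jR_j)<\infty$.

To introduce a cycle weight $\theta>0$, keep only the clocks inside $B_N$. Let $P_N$ be the law of the resulting permutation of $B_N$ at time $\beta$, multiplied by $\theta^{\#\rm cycles}$ and normalized. Define
$$\rho^+(\beta,\theta)=\lim_{k\to\infty}\limsup_{N\to\infty}P_N(L>k),\qquad
\rho^-(\beta,\theta)=\lim_{k\to\infty}\liminf_{N\to\infty}P_N(L>k).$$
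Up to time $\beta$, any finite set of particles stays in some ball. So for $\theta=1$ we have $P_N(L=k)\to P(L=k)$ for each finite $k$, and $\rho^\pm(\beta,1)=\rho(\beta)$. Throughout,
$$w=\max\{\theta,1/\theta\}.$$

\subsection{Existence of infinite cycles}

\begin{theorem}\label{t:main}
Assume \eqref{eq:2.1} and let $\theta>0$.

\noindent (a) If the walk is recurrent, then $\rho^+(\beta,\theta)=0$ for every $\beta>0$.

\noindent (b) If the walk is transient, then for every $\beta>0$,
\begin{equation}\label{eq:2.3}
\rho^-(\beta,\theta)\geq1-20^4\,w^3\,\frac G\beta .
\end{equation}
In particular, $\pi_\beta$ has infinite cycles for all large $\beta$ in the transient case, and for no $\beta$ in the recurrent case.
\end{theorem}

\begin{remark}
(a) The orders $M_j$ may be unbounded, and the rates need no regularity beyond \eqref{eq:2.1}.

\noindent (b) Let $M_j=2$ and $J_j=4^{-j}j^{\alpha}$, $0<\alpha\leq2$. Infinite cycles occur if and only if $\alpha>1$. The Ising model with these couplings orders for every $\alpha>0$, and even with $\log j$ in place of $j^\alpha$ \cite{D2}. So part (a) applies to systems that are connected well enough to break a discrete symmetry. It is a statement of Mermin--Wagner type \cite{MW}, but it also covers $\theta=1$ and non-integer $\theta$, which do not correspond to an ordinary spin system with a continuous symmetry.

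\noindent (c) For $\theta=2$, a magnetic field multiplies the partition function by $E_N\prod\cosh(h\ell)$, where the product runs over the cycle lengths $\ell$ and $h>0$ is proportional to the field \cite{T}. By Jensen's inequality, the logarithm of this factor is at least $V_N(h-k^{-1}\log2)P_N(L>k)$. Thus \eqref{eq:2.3} implies spontaneous magnetization at low temperature for every transient choice of rates.
\end{remark}

\subsection{Properties of the phase with infinite cycles}

In this subsection $\theta=1$.

\begin{theorem}\label{t:cont}
Under \eqref{eq:2.1}, the function $\rho$ is continuous on $[0,\infty)$.
\end{theorem}

\begin{remark}
The cycle of $0$ lies in the cluster of $0$ in the graph of pairs whose clocks have rung. This graph has mean degree at most $\beta R_0$, so $\rho(\beta)=0$ for $\beta<1/R_0$. Hence in the transient case $\beta_c=\inf\{\beta:\rho(\beta)>0\}$ is positive and finite, and there are no infinite cycles at $\beta_c$.
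\end{remark}

Recall that PD(1) is the law of the decreasing rearrangement of the pieces obtained by uniform stick breaking of $[0,1]$.

\begin{theorem}\label{t:pd}
Assume \eqref{eq:2.1} and
\begin{equation}\label{eq:2.4}
c_0=\inf_N V_NJ_N/R_{N-1}>0 .
\end{equation}
Let $\ell_1\geq\ell_2\geq\ldots$ be the cycle lengths under $P_N$, completed by zeros. For every $\beta>0$, the sequence $(\ell_i/V_N)_{i\geq1}$ converges in law, in the product topology, to $(\rho(\beta)Y_i)_{i\geq1}$, where $(Y_i)$ has the law {\rm PD(1)}.
\end{theorem}

\begin{remark}
Thus macroscopic cycles in finite volume and infinite cycles in infinite volume occur at the same values of $\beta$ and have the same density. Cycles of intermediate length carry no mass.
\end{remark}

Finally we consider the $c$-random walk. Here $M_j=M$, and a jump has length $j$ with probability $(1-a)a^{j-1}$, that is, $J_j=(1-a)a^{j-1}/(M^j-M^{j-1})$. We use the parametrization of \cite{BGT}:
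\begin{equation}\label{eq:2.5}
a=\frac cM,\qquad b=\frac{M^2-c}{M(M-1)},\qquad\gamma=\frac{\log c}{\log(M/c)} .
\end{equation}
Then $R_j=ba^j$, $V_j=a^{-j(1+\gamma)}$, and \eqref{eq:2.4} holds. The walk is transient if and only if $c>1$.

\begin{theorem}\label{t:bloch}
For the $c$-random walk with $1<c<M$, as $\beta\to\infty$,
\begin{equation}\label{eq:2.6}
1-\rho(\beta)\sim\sum_{k=1}^\infty p_{k\beta}\sim\frac{H(b\beta)}{(b\beta)^{1+\gamma}},
\end{equation}
where
\begin{equation}\label{eq:2.7}
H(x)=\frac{M-1}M\sum_{j\in\mathbb Z}\frac{(a^jx)^{1+\gamma}}{e^{a^jx}-1},\qquad x>0 .
\end{equation}
The function $H$ is positive, continuous and not constant, and $H(ax)=H(x)$.
\end{theorem}

\begin{remark}
The sum $\sum_kp_{k\beta}$ is the critical density of the free Bose gas associated with the walk. So \eqref{eq:2.6} is the analogue for $\theta=1$ of Bloch's spin wave law, with the familiar exponent $3/2$ when $c=M^{1/3}$. Since $H$ is not constant, $\beta^{1+\gamma}(1-\rho(\beta))$ has no limit, although it converges along each sequence $\beta_0a^{-n}$.
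\end{remark}

\section{Proofs}

We begin with some formulas for the walk. By \eqref{eq:2.2}, $J_k=\sum_{j\geq k}r_j/V_j$. Hence, for each $j$, a particle moves at rate $r_j$ to a uniform point of its $j$-ball. At time $t$ it is uniform in $B_j$, where $j$ is the largest level used so far, and this level is at most $j$ with probability $e^{-tR_j}$. Put $\mathcal V(s)=V_j$ for $R_j\leq s<R_{j-1}$, and $\mathcal V(s)=1$ for $s\geq R_0$. Then
\begin{equation}\label{eq:3.1}
p_t=\sum_{j\geq0}\Big(\frac1{V_j}-\frac1{V_{j+1}}\Big)e^{-tR_j}=\int_0^\infty\frac{te^{-ts}}{\mathcal V(s)}\,ds .
\end{equation}
Denote
$$V(u)=\mathcal V(u/\beta),\qquad S(\beta)=\sum_{k\geq1}p_{k\beta},\qquad q(\lambda)=\sum_{k\geq1}ke^{-\lambda k}=\frac1{4\sinh^2(\lambda/2)} .$$
From \eqref{eq:3.1}, for $\kappa>0$,
\begin{equation}\label{eq:3.2}
\int_0^\infty\frac{du}{u^2V(u)}=\frac G\beta,\qquad\int_0^\infty\frac{q(\kappa u)}{V(u)}\,du=\frac{S(\kappa\beta)}\kappa .
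\end{equation}
We will often use the elementary bounds
\begin{equation}\label{eq:3.3}
q(\lambda)\leq\lambda^{-2},\qquad k^2e^{-\lambda k}\leq2\sum_{i\leq k}ie^{-\lambda i}\leq2q(\lambda),\quad k\geq1 .
\end{equation}

\vglue.3cm
\noindent{\bf Ordering the transpositions by range}
\vglue.3cm
\noindent
Let $T=\beta R_0$, $t_j=T-\beta R_j$ and $T_N=t_{N-1}+\beta V_NJ_N$. Since $r_N\leq V_NJ_N\leq R_{N-1}$, we have $t_N\leq T_N\leq T$. For a time $t$ we always write
$$u=T-t .$$
Define a process $(\sigma_t)_{0\leq t\leq T_N}$ of permutations of $B_N$, starting from the identity, as follows. {\it Stage} $j$ is the interval $[t_{j-1},t_j]$ for $j<N$, and $[t_{N-1},T_N]$ for $j=N$. In stage $j$, each pair of points in a common $j$-ball is transposed at rate $1/V_j$. During that stage $\sigma_t$ preserves every $j$-ball. Note that $V(u)=V_j$ for $t_{j-1}<t\leq t_j$.

We weight the law of the whole path by $\theta^{\#{\rm cycles}(\sigma_{T_N})}$ and normalize. Let $X_t$ be the length of the cycle of $0$ in $\sigma_t$.

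\begin{lemma}\label{l:stage}
Under the weighted law, $\sigma_{T_N}$ has the distribution $P_N$. The process is Markov, and each transposition rate is multiplied by a factor in $[1/w,w]$ that depends on the time and the state. For $t\leq T_N$ and $k\geq1$,
\begin{equation}\label{eq:3.4}
P(X_t=k)\leq e^{wku}P_N(L=k),\qquad|P(X_t\leq k)-P_N(L\leq k)|\leq wku .
\end{equation}
\end{lemma}

\begin{proof}
For a ball $B$, let $K_B=\sum_{\{x,y\}\subset B}((x\,y)-1)$, an element of the group algebra. It commutes with all permutations supported in $B$, and with all those supported outside $B$. Two balls are nested or disjoint, so all the $K_B$ commute. The unweighted law at time $\beta$ is
$$\exp\Big(\beta\sum_{j<N}\frac{r_j}{V_j}\sum_{j\text{-balls }B\subset B_N}K_B+\beta J_NK_{B_N}\Big).$$
This factors into the exponentials belonging to the successive stages. The weight depends only on the final permutation, which proves the first assertion.

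The weighted process is the Doob transform with
$$h_t(\sigma)=E\,\theta^{\#{\rm cycles}(\eta_t\sigma)},$$
where $\eta_t$ is the product of the unweighted transpositions after time $t$. If $\tau$ is a transposition, then $\eta_t\tau\sigma=(\eta_t\tau\eta_t^{-1})\eta_t\sigma$ has one cycle more or one cycle fewer than $\eta_t\sigma$. Hence $h_t(\tau\sigma)/h_t(\sigma)\in[1/w,w]$.

Consequently a given set of at most $k$ points is touched by transpositions at rate at most $wk$. Conditionally on the past, it remains untouched after time $t$ with probability at least $e^{-wku}$. Apply this to $\{\sigma_t(0),\ldots,\sigma_t^k(0)\}$. If this set is untouched, the first $k$ iterates of $0$ do not change. This gives \eqref{eq:3.4}.
\end{proof}

For $\theta=1$ and $t\leq t_n$, the restrictions of $\sigma_t$ to distinct $n$-balls are independent, and their law does not depend on $N\geq n$. In that case we may let $N\to\infty$, and \eqref{eq:3.4} holds with $P$ in place of $P_N$ for all $t<T$.

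\vglue.3cm
\noindent{\bf The empirical Laplace transform}
\vglue.3cm
\noindent
Consider stage $j$ and a $j$-ball $B$, and write $V=V_j$. Let $\ell=\ell(x)$ be the length of the cycle of $x$ in $\sigma_t$, and let $\Av$ denote the average over $x\in B$. For a positive affine function $\lambda=\lambda(t)$ with slope $-\nu$, put
$$Z_t=Z^B_t=\Av e^{-\lambda\ell},\qquad W_t=\Av\ell e^{-\lambda\ell} .$$
We write $Z^B_t(\lambda)$ when the parameter has to be displayed. The weighted process is invariant under translations of $B_N$, so $EZ_t=Ee^{-\lambda X_t}$. In particular, this expectation is continuous from one stage to the next.

\begin{lemma}\label{l:drift}
During the stage, $dZ_t=D_t\,dt+d\xi_t$, where $\xi$ is a martingale whose jumps are at most $2/(\lambda V)$ in absolute value, and
\begin{align}
D_t&\leq\Big(\nu-\frac{1-Z_t}w\Big)W_t+\frac{wq(\lambda)+\Av\ell^2e^{-\lambda\ell}}V\label{eq:3.5}\\
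&\leq\Big(\nu-\frac{1-Z_t}w\Big)W_t+\frac{3wq(\lambda)}V,\label{eq:3.6}\\
\frac{d\langle\xi\rangle_t}{dt}&\leq\frac{6wq(\lambda)}V .\label{eq:3.7}
\end{align}
If $\nu=w$, then also
\begin{equation}\label{eq:3.8}
D_t\geq\frac1{wV}\Av\sum_{k\leq\ell}ke^{-\lambda k} .
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi(k)=ke^{-\lambda k}$, and let $k_1,k_2,\ldots$ be the cycle lengths in $B$. Then $Z=V^{-1}\sum_i\varphi(k_i)$. The function $\varphi$ is subadditive, so every merger decreases $Z$ and every splitting increases it.

Without the weight, cycles $i$ and $i'$ merge at rate $k_ik_{i'}/V$. The drift due to mergers is
\begin{align*}
D^-&=\frac1{V^2}\sum_ik_i\varphi(k_i)\sum_{i'\neq i}(\varphi(k_{i'})-k_{i'})\\
&=-(1-Z)W+\frac1V\Av\varphi(\ell)(\ell-\varphi(\ell)).
\end{align*}
For each $k=1,\ldots,k_i-1$, cycle $i$ contains $k_i$ ordered pairs $(x,\sigma_t^k(x))$. Transposing such a pair gives cycles of lengths $k$ and $k_i-k$. So the drift due to splittings is
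\begin{align*}
D^+&=\frac1{2V^2}\sum_ik_i\sum_{k<k_i}\big(\varphi(k)+\varphi(k_i-k)-\varphi(k_i)\big)\\
&=\frac1V\Av\Big(\sum_{k<\ell}\varphi(k)-\frac{\ell-1}2\varphi(\ell)\Big).
\end{align*}
The change of $\lambda$ contributes $\nu W$. By Lemma \ref{l:stage},
$$\nu W+wD^-+D^+/w\leq D\leq\nu W+D^-/w+wD^+ .$$
The upper bound gives \eqref{eq:3.5}, and then \eqref{eq:3.3} gives \eqref{eq:3.6}. Dropping the terms $\varphi(k_{i'})$ in $D^-$ shows that $W+D^-\geq V^{-1}\Av\ell\varphi(\ell)$. Inserting this in the lower bound gives \eqref{eq:3.8}.

Joining or creating two cycles of lengths $k,k'$ changes $Z$ by at most $(\varphi(k)+\varphi(k'))/V\leq2/(\lambda V)$. Summing the squares of these changes against the rates,
$$\frac{d\langle\xi\rangle_t}{dt}\leq\frac{2w}V\Av\varphi(\ell)^2+\frac{2w}{V^2}\sum_{k<V}\varphi(k)^2 .$$
Now \eqref{eq:3.7} follows from $\varphi(\ell)^2\leq2q(\lambda)$ and $\varphi(k)\leq V$.
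\end{proof}

\vglue.3cm
\noindent{\bf Proof of Theorem \ref{t:main}(a)}
\vglue.3cm
\noindent
Take $\lambda=wu$ in \eqref{eq:3.8}, take expectations and integrate. For $\beta R_N\leq u_*<T$,
\begin{equation}\label{eq:3.9}
Ee^{-wu_*X_{T-u_*}}\geq\frac1w\int_{u_*}^T\sum_{k\geq1}ke^{-wuk}P(X_{T-u}\geq k)\frac{du}{V(u)} .
\end{equation}
Suppose that $\rho^+=\rho^+(\beta,\theta)>0$. Choose $0<\varepsilon<\min\{1,T\}$ with $e^{w\varepsilon}(1-\rho^+/2)\leq1-\rho^+/4$. Given $u_*\in(0,\varepsilon)$, there is an $N$ such that $\beta R_N<u_*$ and $P_N(L>\varepsilon/u_*)\geq\rho^+/2$. By \eqref{eq:3.4}, for $u_*\leq u\leq\varepsilon$,
$$P(X_{T-u}\leq\varepsilon/u)\leq e^{w\varepsilon}P_N(L\leq\varepsilon/u)\leq1-\rho^+/4 .$$
Keeping only the terms $k\leq\varepsilon/u$ in \eqref{eq:3.9}, we obtain
$$1\geq\frac{\rho^+e^{-w}\varepsilon^2}{16w}\int_{u_*}^\varepsilon\frac{du}{u^2V(u)} .$$
Let $u_*\to0$. By \eqref{eq:3.2}, $G<\infty$, so the walk is transient.\qed

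\vglue.3cm
\noindent{\bf A finite volume criterion}
\vglue.3cm
\noindent
The upper bound \eqref{eq:3.6} is useful only while $Z$ stays away from $1$. This fails in some balls at every level. The next proposition shows that these failures do not accumulate.

\begin{proposition}\label{p:stab}
Let $0<\kappa\leq1/10$ and $\lambda=\kappa u/w$. Let $n=0$ with $\theta$ arbitrary, or $n\geq0$ with $\theta=1$. Put
$$m=EZ^{B_n}_{t_n},\qquad v={\rm Var}\,Z^{B_n}_{t_n},\qquad d=w\int_0^{\beta R_n}\frac{q(\kappa u/w)}{V(u)}\,du .$$
If $m\leq1-10\kappa$ and $v+d\leq\kappa^2$, then
\begin{equation}\label{eq:3.10}
1-\rho^-(\beta,\theta)\leq\mu:=m+\frac{v+d}\kappa .
\end{equation}
Moreover, there are numbers $s_j$ with $\sum_{j>n}s_j\leq3v+31d$ and the following property. For each $j$-ball $B$, $n<j\leq N$, there is a martingale $U^B$ starting from $0$ such that
\begin{equation}\label{eq:3.11}
Z^B_t\leq\mu+U^B_t,\qquad\langle U^B\rangle_t\leq s_j,\qquad t_{j-1}\leq t\leq t_j .
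\end{equation}
\end{proposition}

\begin{proof}
Let $\delta_j=wV_j^{-1}\int_{t_{j-1}}^{t_j}q(\lambda)\,dt$, so that $\sum_{j>n}\delta_j=d$. Define $s_n=v$, $\mu_n=m$, and for $j>n$,
\begin{equation}\label{eq:3.12}
s_j=\frac{36}{25}\Big(\frac{s_{j-1}}2+6\delta_j\Big),\qquad\mu_j=\mu_{j-1}+3\delta_j+\frac{s_j}{50\kappa} .
\end{equation}
Summing the first recursion gives $\sum_{j>n}s_j=(18v+216d)/7\leq3v+31d$. Therefore
$$\mu_j\leq m+3d+\frac{3v+31d}{50\kappa}\leq\mu\leq1-9\kappa .$$

We construct $U^B$ by induction on $j$, so that \eqref{eq:3.11} holds with $\mu_j$ in place of $\mu$. The martingales will have finite variation, and those of distinct $j$-balls will have no common jump times. Thus they will be orthogonal, although for $\theta\neq1$ they need not be independent.

For $j=n$ we need the bound only at time $t_n$. If $n=0$, then $Z^B_0=m$, and we take $U^B=0$. If $n>0$, replace the filtration before $t_n$ by one that discloses the restrictions of $\sigma_{t_n}$ to the $n$-balls one at a time, at distinct deterministic instants (which may be taken negative). Let $U^B$ jump from $0$ to $Z^B_{t_n}-m$ when $B$ is disclosed. Since $\theta=1$, the restrictions are independent. So $U^B$ is a martingale, and $\langle U^B\rangle\leq v$.

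Now let $B$ be a $j$-ball with $j>n$. Put
$$\tau=\inf\{t\in[t_{j-1},t_j]:Z^B_t>1-\kappa\},\qquad\inf\emptyset=\infty .$$
Up to time $t_{j-1}$, let $\widetilde U$ be the average of the martingales of the $M_j$ sub-balls of $B$. Afterwards, let it have the increments of the martingale $\xi$ of Lemma \ref{l:drift}, stopped at $\tau$. Orthogonality and \eqref{eq:3.7} give
\begin{equation}\label{eq:3.13}
\langle\widetilde U\rangle_{t_j}\leq\frac{s_{j-1}}{M_j}+6\delta_j\leq\frac{25}{36}s_j .
\end{equation}
At time $t_{j-1}$, $Z^B$ is the average of the corresponding quantities for the sub-balls. Before $\tau$ the first term in \eqref{eq:3.6} is non-positive, because $\nu=\kappa/w$. Hence
\begin{equation}\label{eq:3.14}
Z^B_t\leq\mu_{j-1}+3\delta_j+\widetilde U_t,\qquad t_{j-1}\leq t\leq\tau\wedge t_j .
\end{equation}

To get a bound that remains valid after $\tau$, let $\psi$ vanish on $(-\infty,0]$ and satisfy $\psi'(x)=\min\{x/(25\kappa),1/5\}$ for $x\geq0$. Then $\psi(8\kappa)\geq\kappa$. If $\tau\leq t$, then \eqref{eq:3.14} and $Z^B_\tau\geq1-\kappa$ give
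$$\widetilde U_t=\widetilde U_\tau\geq1-\kappa-\mu_{j-1}-3\delta_j\geq8\kappa .$$
In this case $\mu_{j-1}+3\delta_j+\widetilde U_t+\psi(\widetilde U_t)\geq1\geq Z^B_t$. Thus, whether or not $\tau\leq t$,
\begin{equation}\label{eq:3.15}
Z^B_t\leq\mu_{j-1}+3\delta_j+\widetilde U_t+\psi(\widetilde U_t),\qquad t_{j-1}\leq t\leq t_j .
\end{equation}

Write the Doob--Meyer decomposition $\widetilde U+\psi(\widetilde U)=U^B+A$. By the change of variables formula, $A$ is the compensator of the sum, over the jumps $\Delta$ of $\widetilde U$, of
$$\psi(\widetilde U_-+\Delta)-\psi(\widetilde U_-)-\psi'(\widetilde U_-)\Delta\leq\frac{\Delta^2}{50\kappa} .$$
Hence $A\leq\langle\widetilde U\rangle/(50\kappa)\leq s_j/(50\kappa)$. With \eqref{eq:3.15}, this gives $Z^B_t\leq\mu_j+U^B_t$. The function $x+\psi(x)$ is Lipschitz with constant $6/5$, so $\langle U^B\rangle\leq\frac{36}{25}\langle\widetilde U\rangle\leq s_j$ by \eqref{eq:3.13}. Finally, $U^B$ jumps only at transpositions or disclosures inside $B$. This completes the induction.

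Taking expectations in \eqref{eq:3.11} with $j=N$, and using \eqref{eq:3.4}, we get
$$P_N(L\leq k)\leq P(X_{t_N}\leq k)+wk\beta R_N\leq e^{k\kappa\beta R_N/w}\mu+wk\beta R_N .$$
Letting $N\to\infty$ and then $k\to\infty$ proves \eqref{eq:3.10}.
\end{proof}

\vglue.3cm
\noindent{\bf Proof of Theorem \ref{t:main}(b)}
\vglue.3cm
\noindent
Take $n=0$ and $\kappa=1/20$. We may assume that $\beta\geq\kappa^{-4}w^3G$, since otherwise there is nothing to prove. We have $v=0$. By \eqref{eq:3.2}, \eqref{eq:3.3} and $G\geq1/R_0$,
$$m=e^{-\kappa T/w}\leq\frac{wG}{\kappa\beta}\leq\frac12,\qquad d\leq\frac{w^3G}{\kappa^2\beta}\leq\kappa^2 .$$
Proposition \ref{p:stab} gives $1-\rho^-\leq(\kappa^{-1}+\kappa^{-3})w^3G/\beta$, which implies \eqref{eq:2.3}.\qed

\vglue.3cm
From now on $\theta=w=1$. The remaining proofs use a law of large numbers.

\begin{lemma}\label{l:lln}
Let $F_{n,k}$ be the fraction of points of $B_n$ whose cycle in $\sigma_{t_n}$ has length at most $k$. For fixed $k\geq1$ and $\kappa>0$, as $n\to\infty$,
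$$F_{n,k}\to P(L\leq k),\qquad Z^{B_n}_{t_n}(\kappa\beta R_n)\to1-\rho(\beta)\qquad\hbox{in }L^1 .$$
\end{lemma}

\begin{proof}
Let $i<n$. As in the proof of \eqref{eq:3.4}, the indicator that a given point lies in a cycle of length at most $k$ changes between $t_i$ and $t_n$ with probability at most $k\beta R_i$. So $F_{n,k}$ is within $k\beta R_i$, in $L^1$, of an average of $V_n/V_i$ independent copies of $F_{i,k}$. Their mean is within $k\beta R_i$ of $P(L\leq k)$. Letting $n\to\infty$ and then $i\to\infty$ gives the first limit.

Let $u=\beta R_n$ and $A>0$. Consider separately the cycles of length at most $k$, those of length in $(k,A/u]$, and the longer ones. The first inequality in \eqref{eq:3.4} gives
$$E|Z^{B_n}_{t_n}(\kappa u)-F_{n,k}|\leq\kappa uk+e^AP(k<L<\infty)+e^{-\kappa A} .$$
Let $n$, $k$ and $A$ tend to infinity, in this order.
\end{proof}

\vglue.3cm
\noindent{\bf Proof of Theorem \ref{t:cont}}
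\vglue.3cm
\noindent
The total rate at a site is at most $R_0$. Hence $\beta\mapsto P(L>k)$ is Lipschitz with constant $kR_0$, and $\rho=\inf_kP(L>k)$ is upper semicontinuous. It remains to prove lower semicontinuity at a point $\beta_0$ with $\rho(\beta_0)>0$. By Theorem \ref{t:main}(a), the walk is then transient.

Let $\kappa=\rho(\beta_0)/11$ and $0<\varepsilon<\kappa^2$. In the notation of Proposition \ref{p:stab},
$$d\leq d':=\frac1{\kappa^2\beta}\int_0^{R_n}\frac{ds}{s^2\mathcal V(s)},$$
and $d'\to0$ as $n\to\infty$. By Lemma \ref{l:lln} and $0\leq Z\leq1$, we can fix $n$ such that at $\beta=\beta_0$,
$$m<1-\rho(\beta_0)+\varepsilon,\qquad v+d'<\varepsilon .$$
The quantities $m$ and $v$ refer to a finite Markov chain, so they are continuous in $\beta$, as is $d'$. Both inequalities therefore hold in a neighborhood of $\beta_0$. There Proposition \ref{p:stab} applies, and it gives $\rho(\beta)\geq\rho(\beta_0)-\varepsilon-\varepsilon/\kappa$. Since $\varepsilon$ is arbitrary, the proof is complete.\qed

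\vglue.3cm
\noindent{\bf Proof of Theorem \ref{t:pd}}
\vglue.3cm
\noindent
Write $\rho=\rho(\beta)$. The space $\Sigma=\{x_1\geq x_2\geq\ldots\geq0:\sum x_i\leq1\}$ is compact in the product topology. Since $x_i\leq1/i$, this topology is given by the supremum norm. Let $x$ be a limit in law of $(\ell_i/V_N)$ along a subsequence.

We first show that $\sum x_i=\rho$ almost surely. By Lemma \ref{l:lln} and $T_N-t_N\to0$, the fraction of points in cycles of $\sigma_{T_N}$ longer than $k$ tends to $P(L>k)$ in probability. Hence $\sum x_i\leq\rho$. This finishes the proof if $\rho=0$, so assume $\rho>0$.

Let $\kappa=\rho/2$, $0<\varepsilon<\rho/6$ and $A>0$. Apply Lemma \ref{l:drift} to the last stage, with
$$\lambda(t)=\kappa(T_N-t)+A/V_N .$$
By \eqref{eq:2.4}, $\lambda(t_{N-1})\geq\kappa c_0\beta R_{N-1}$. Lemma \ref{l:lln}, applied to the sub-balls, then gives $Z_{t_{N-1}}\leq1-\rho+\varepsilon$ with probability tending to $1$. By \eqref{eq:3.3},
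$$\int_{t_{N-1}}^{T_N}\frac{q(\lambda)}{V_N}\,dt\leq\frac1{\kappa A} .$$
Choose $A$ so large that $3/(\kappa A)\leq\varepsilon$ and $6/(\kappa A\varepsilon^2)\leq\varepsilon$. By \eqref{eq:3.7} and Doob's inequality, the martingale $\xi$, started from $0$, stays below $\varepsilon$ with probability at least $1-\varepsilon$. When both events occur, \eqref{eq:3.6} shows that $Z$ never exceeds $1-\rho+3\varepsilon<1-\kappa$.

At time $T_N$, the fraction of points in cycles of length at most $\eta V_N$ is at most $e^{A\eta}Z_{T_N}$. For small $\eta$ this is at most $1-\rho+4\varepsilon$. There are at most $1/\eta$ longer cycles, so $P(\sum_{i\leq1/\eta}x_i\geq\rho-4\varepsilon)\geq1-\varepsilon$. Hence $\sum x_i=\rho$ almost surely.

Next we identify the law of $x$. Define a kernel $\mathcal K$ on $\Sigma$ as follows. Sample two indices independently, choosing $i$ with probability $x_i$ and no index with probability $1-\sum x_i$. If two distinct indices are obtained, merge the two parts. If the same index is obtained twice, split that part uniformly. Otherwise do nothing. Then reorder.

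Ignoring the indices above $k$ changes the outcome by at most $2/k$ in the supremum norm. It follows that $\mathcal Kf$ is continuous whenever $f$ is. The effect of one uniform transposition on $(\ell_i/V_N)$ differs from $\mathcal K$ only in sampling without replacement and in rounding to multiples of $1/V_N$. So its action on a continuous $f$ is uniformly close to $\mathcal Kf$ for large $N$.

The last stage consists of a Poisson number of independent uniform transpositions, with mean $\beta V_NJ_N(V_N-1)/2$. The walk is transient, so $V_{N-1}R_{N-1}\to\infty$, and by \eqref{eq:2.4} this mean tends to infinity. Hence one extra transposition changes the law of $\sigma_{T_N}$ by $o(1)$ in total variation. Therefore the law of $x$ is invariant under $\mathcal K$.

For $x/\rho$, the kernel acts as $(1-\rho^2)I+\rho^2\mathcal K$. So the law of $x/\rho$ is invariant under $\mathcal K$ and is carried by the sequences with sum $1$. By the theorem of Diaconis, Mayer-Wolf, Zeitouni and Zerner \cite{DMZZ}, PD(1) is the only probability law with these two properties.\qed

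\vglue.3cm
\noindent{\bf Proof of Theorem \ref{t:bloch}}
\vglue.3cm
\noindent
Put $\alpha=1+\gamma>1$ and $\omega=1-\rho(\beta)$. By \eqref{eq:3.1},
$$S(\beta)=\frac{M-1}M\sum_{j\geq0}\frac{a^{j\alpha}}{e^{b\beta a^j}-1} .$$
For large $x$, the terms with $j<0$ in \eqref{eq:2.7} have an exponentially small sum. This gives the second equivalence in \eqref{eq:2.6}. The series \eqref{eq:2.7} converges locally uniformly, so $H$ is continuous, and clearly $H>0$ and $H(ax)=H(x)$. Unfolding the sum, the $k$-th Fourier coefficient of the periodic function $y\mapsto H(e^y)$ is
$$\frac{M-1}{M\log(1/a)}\,\Gamma(z_k)\zeta(z_k),\qquad z_k=\alpha-\frac{2\pi ik}{\log(1/a)} .$$
It does not vanish, since ${\rm Re}\,z_k>1$. So $H$ is not constant. We also see that $S(\beta)$ is of order $\beta^{-\alpha}$, and that
\begin{equation}\label{eq:3.16}
\lim_{\varepsilon\to0}\limsup_{\beta\to\infty}\frac{S((1-\varepsilon)\beta)}{S(\beta)}=1 .
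\end{equation}

We now bound $\omega$ from below. By \eqref{eq:3.4}, $Ee^{-uX_t}\leq\omega$ for all $t<T$. Hence $P(X_t\geq k)\geq1-e^A\omega$ when $ku\leq A$. Also, $\sum_{k>A/u}ke^{-uk}\leq e^{-A/2}q(u/2)$. By Theorem \ref{t:main}(b), $\omega\to0$. So \eqref{eq:3.9} and \eqref{eq:3.2} give, for fixed $A$ and large $\beta$,
$$\omega\geq(1-e^A\omega)\Big(S(\beta)-2e^{-A/2}S(\beta/2)-\int_T^\infty q(u)\,du\Big).$$
The last integral is exponentially small in $\beta$. Letting $\beta\to\infty$ and then $A\to\infty$ yields $\liminf\omega/S(\beta)\geq1$.

For the upper bound, apply Proposition \ref{p:stab} with $n=0$ and $\kappa=1/20$. By \eqref{eq:3.2}, $d\leq S(\kappa\beta)/\kappa$, so
\begin{equation}\label{eq:3.17}
\mu+\sum_js_j\leq C\beta^{-\alpha} .
\end{equation}
For $u\leq T=b\beta$ we have $V(u)\geq(b\beta/u)^\alpha$, and hence $uV(u)\geq b\beta$. By Lemma \ref{l:drift}, the martingales $\xi$ used in the proposition have jumps at most $C/\beta$. In its inductive step the compensator is continuous, because $n=0$. So new jumps are multiplied by at most $6/5$, and jumps inherited from sub-balls by at most $3/5$. Thus all the $U^B$ have jumps at most $C/\beta$.

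The Burkholder--Rosenthal inequality \cite{Bu} states that $EU_t^4\leq C(E\langle U\rangle_t^2+E\sum_{s\leq t}(\Delta U_s)^4)$. Together with \eqref{eq:3.17}, it gives
\begin{equation}\label{eq:3.18}
\sum_j\sup_{t\leq t_j}E(U^{B_j}_t)^4\leq C\sum_j(s_j^2+\beta^{-2}s_j)=o(\beta^{-\alpha}).
\end{equation}

Fix $0<\varepsilon<1/2$, and take $\beta$ so large that $\mu\leq\varepsilon/2$. We use Lemma \ref{l:drift} once more, now with $\lambda=(1-\varepsilon)u$. Since $\lambda/2\geq u/4\geq\kappa u$, \eqref{eq:3.11} shows that for $t_{j-1}\leq t\leq t_j$,
$$Z^{B_j}_t(\lambda)\leq Z^{B_j}_t(\lambda/2)\leq\mu+U^{B_j}_t .$$
We have $W\leq1/\lambda\leq2/u$. By \eqref{eq:3.3}, $\Av\ell^2e^{-\lambda\ell}\leq2q(u/4)Z(\lambda/2)$. The first term in \eqref{eq:3.5} equals $(Z(\lambda)-\varepsilon)W$. Therefore
$$ED_t\leq\frac2uP\big(U^{B_j}_t>\varepsilon/2\big)+\frac{q((1-\varepsilon)u)+2\mu q(u/4)}{V(u)} .$$
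The integral of $1/u$ over each interval $[t_{j-1},t_j]$ is $\log(1/a)$. Integrate over $[0,t_n]$ and let $n\to\infty$. Lemma \ref{l:lln}, Markov's inequality, \eqref{eq:3.18} and \eqref{eq:3.2} give
$$\omega\leq e^{-T/2}+\varepsilon^{-4}o(\beta^{-\alpha})+\frac{S((1-\varepsilon)\beta)}{1-\varepsilon}+8\mu S(\beta/4).$$
By \eqref{eq:3.16} and \eqref{eq:3.17}, $\limsup\omega/S(\beta)\leq1$.\qed

\section{Comments}

We close with some limitations of the results.

\subsection{A single critical time}

In the transient case we have shown that $\{\beta:\rho(\beta)>0\}$ is open, is bounded away from $0$, and contains a half-line. We have not shown that it is a half-line, or that $\rho$ is monotone.

\subsection{Other cycle weights}

Theorems \ref{t:cont}, \ref{t:pd} and \ref{t:bloch} are proved for $\theta=1$ only. Following \cite{GUW}, one expects the law PD($\theta$) in Theorem \ref{t:pd}. This would require more information about the rates in Lemma \ref{l:stage} than the bounds used here.

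\subsection{Rates that are not monotone}

The generators belonging to different distances commute even if $(J_j)$ is not monotone. Each stage is then a stirring on a complete multipartite graph, and the cycle lengths alone no longer form a Markov process. We expect Theorem \ref{t:main} to remain true, but we have no proof.

\subsection{Euclidean lattices}

On $\mathbb Z^d$ the generators of overlapping boxes do not commute, so Lemma \ref{l:stage} has no direct counterpart. Formula \eqref{eq:2.6} suggests that $1-\rho(\beta)\sim\zeta(d/2)(4\pi\beta)^{-d/2}$ for $d\geq3$, when each edge has rate $1$. Our method does not prove this.

\def\refname{\hbox{\normalsize\bf References}}
\end{document}
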